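\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cR{\mathcal{R}}
\newcommand\cU{\mathcal{U}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Extinction with drifts of bounded energy]
{Finite-time extinction for the advection-diffusion equation with drifts of bounded energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the torus of dimension $d\geq2$, every solution of the
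advection-diffusion equation can be brought exactly to its mean value in
finite time by a divergence-free drift that stays bounded in all $L_{p}$,
$p<\infty$. Thus backward uniqueness fails for subcritical drifts, and a
bound on the kinetic energy does not prevent perfect mixing at positive
diffusivity. The threshold is found exactly: extinction is possible under
the constraint $\|b_{t}\|_{L_{p}}\leq C\theta(p)$, $p\geq 2$, if and only if
$\int^{\infty}\theta^{-2}(p)\,dp<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the question whether a nonzero solution of
\begin{equation}\label{eq}
\partial_{t}u+b\cdot\nabla u=\Delta u,\qquad \dv b=0,
\end{equation}
on a torus can become zero in finite time. By the classical backward
uniqueness theorems \cite{LM}, \cite{AN}, \cite{BT} it cannot if
$\sup_{x}|b|$ is square integrable in time. In the theory of mixing the same
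phenomenon is called perfect mixing, and a basic constraint there is a bound
on the kinetic energy $\int|b|^{2}\,dx$. Without diffusion this constraint
allows perfect mixing in finite time, see \cite{LLNMD}. Miles and Doering
\cite{MD} asked how fast such flows can mix when diffusion is present. Their
computations pointed to a smallest attainable length scale. Adapting an
argument of Poon \cite{Po}, they proved a double exponential lower bound for
solutions, and so excluded perfect mixing, but only when $|b|$ is bounded
pointwise. The case of bounded energy was left open.

The work nearest to ours is that of Rowan \cite{Ro}, who showed that the
double exponential rate is attained by a bounded drift. Kukavica and Xu
\cite{KX} recently obtained sharp lower bounds in the whole space for bounded
drifts and singular potentials. In these papers solutions never vanish, and
the total dissipation constructed in \cite{HR} occurs only in the limit of
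vanishing diffusivity. We show that at fixed diffusivity extinction is
possible with bounded energy, and in fact with much more integrability. We
know of no earlier example with $b$ bounded in $L_{2}$, or with $b$ in the
Ladyzhenskaya--Prodi--Serrin class.

Let $d\geq2$ and $\bT=\bR/2\pi\bZ$. We write points of $\bT^{d}$ as $(x,y)$
with $x\in\bT^{d-1}$, $y\in\bT$. The Lebesgue measure on a torus, or on a
period, is normalized to have mass one. By $\|\cdot\|_{p}$ we denote the
$L_{p}$-norm, $\|\cdot\|=\|\cdot\|_{2}$, and $W^{n}_{2}$ are the Sobolev
spaces. Since \eqref{eq} preserves the mean, we work in the space $\cH$ of
real functions in $L_{2}(\bT^{d})$ with mean zero. The notation $u_{t}$ means
$u(t,\cdot)$, and $e_{k}=\sin ky$.

\begin{definition}
A {\em drift\/} on $[0,T)$ is a smooth $\bR^{d}$-valued function $b$ on
$[0,T)\times\bT^{d}$ with $\dv b_{t}=0$. A {\em control\/} of duration $T$ is a
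drift on $[0,T)$ that vanishes for $t$ near $0$ and near $T$. For a control
$b$ we denote by $S_{b}$ the operator $u_{0}\mapsto u_{T}$ defined by
\eqref{eq}.
\end{definition}

Controls can be applied one after another. The norm $\|u_{t}\|$ does not
increase, so that $S_{b}$ is a contraction in $\cH$.

Fix a nondecreasing function $\theta:[1,\infty)\to[1,\infty)$ and introduce
the norm of Yudovich type (cf.~\cite{Yu})
$$
\|f\|_{\theta}=\sup_{p\geq2}\frac{\|f\|_{p}}{\theta(p)}\leq\|f\|_{\infty}.
$$
The main result is the following.

\begin{theorem}\label{theorem main}
Suppose that
\begin{equation}\label{osgood}
\int_{1}^{\infty}\frac{dp}{\theta^{2}(p)}<\infty .
\end{equation}

{\rm(i)} For any $\varepsilon>0$ there exist an integer $k\geq1$,
$T\leq\varepsilon$, and a drift $b$ on $[0,T)$ such that
$\sup_{t<T}\|b_{t}\|_{\theta}\leq\varepsilon$ and the solution of \eqref{eq}
with $u_{0}=e_{k}$ satisfies
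\begin{equation}\label{ext}
\lim_{t\uparrow T}\big(\|u_{t}\|+\|b_{t}\|_{\theta}\big)=0 .
\end{equation}

{\rm(ii)} There is a constant $E=E(d,\theta)$ such that for every
$u_{0}\in\cH$ there exist $T<\infty$ and a drift $b$ on $[0,T)$ for which
$\sup_{t<T}\|b_{t}\|_{\theta}\leq E$ and \eqref{ext} holds.
\end{theorem}

The proof occupies Section \ref{section main}.

\begin{remark}
If $(u_{t},b_{t})$ satisfies \eqref{eq}, then $(u_{\kappa t},\kappa b_{\kappa t})$
satisfies the same equation with $\kappa\Delta$ in place of $\Delta$. Take
$\theta(p)=p$. Then assertion (ii) says that, for any energy budget and all
sufficiently small $\kappa>0$, every initial state can be mixed perfectly in
finite time within that budget. In particular, no analog of the lower bounds
of \cite{MD} holds under the energy constraint.
\end{remark}

\begin{remark}
Set $b_{t}=0$ and $u_{t}=0$ for $t\geq T$. Then $b$ is continuous and bounded
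as an $L_{p}$-valued function for every $p<\infty$, and $u$ is an energy
solution on $[0,\infty)$. Hence, on the torus, no condition
$b\in L_{q}((0,T),L_{p})$ with $p<\infty$ implies backward uniqueness. This is
so even if the norm is small and $d/p+2/q<1$, when the forward problem is well
posed.
\end{remark}

The second result shows that \eqref{osgood} cannot be relaxed.

\begin{theorem}\label{theorem converse}
Suppose that the integral in \eqref{osgood} diverges. Let $T<\infty$, let $b$
be a drift on $[0,T)$ with $\sup_{t<T}\|b_{t}\|_{\theta}<\infty$, and let
$0\ne u_{0}\in\cH$. Then $\inf_{t<T}\|u_{t}\|>0$.
\end{theorem}

This theorem is proved in Section \ref{section converse}. The method is the
known one: the Dirichlet quotient of \cite{AN} and \cite{BT}, with room for a
logarithmic loss as in Kukavica \cite{Ku}.

\begin{example}
For $\theta(p)=p^{1/\alpha}$ the norm $\|\cdot\|_{\theta}$ is equivalent to
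the Orlicz norm that measures the integrability of $\exp|b|^{\alpha}$.
Extinction is possible if and only if $\alpha<2$. For $d=2$ we have
$\|b\|_{p}\leq Cp^{1/2}\|b\|_{W^{1}_{2}}$, so a bound on both the energy and
the enstrophy excludes it. Our theorems do not decide the case of bounded
enstrophy for $d\geq3$.
\end{example}

\begin{remark}
Building counterexamples by passing from one Fourier mode to the next goes
back to Pli\'s \cite{Pl} and Meshkov \cite{Me}, and was carried out for
\eqref{eq} in \cite{Ro}. Lemma \ref{lemma damping} is a one-dimensional
version of the mechanism of \cite{Ro}. Removing a small error by a Newton
iteration on successive time intervals, as in Lemma \ref{lemma track}, is an
idea of \cite{ACU} and \cite{Ro}. In that lemma we also use algebraic
solvability in the spirit of \cite{CL}, and the classical fact that an
oscillating flow increases the effective diffusivity. What is new is that each
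passage goes through an intermediate wave concentrated in thin strips, so that
the drift has to be large only on a set of very small measure.
\end{remark}

\section{Auxiliary results}

Below $C$ denotes constants that may change from line to line. The first lemma
says that a state close to $e_{k}$ can be moved onto a prescribed nearby
trajectory of the heat equation, with any accuracy and at almost no cost.

\begin{lemma}\label{lemma track}
There exist $N$ and $k_{0}$, depending only on $d$, with the following
property. Let $k\geq k_{0}$, let $u_{0},\Theta_{0}\in\cH$,
$$
\|u_{0}-e_{k}\|\leq k^{-N},\qquad\|\Theta_{0}-e_{k}\|\leq k^{-N},
$$
and let $\Theta_{0}$ be a trigonometric polynomial in $y$ of degree at most
$k$. Set $\Theta_{\sigma}=e^{\sigma\Delta}\Theta_{0}$. Then for any
$\varepsilon>0$ there is a control $b$ of duration at most $k^{-2}$ such that
$|b|\leq1/k$ and $\|S_{b}u_{0}-\Theta_{k^{-2}}\|\leq\varepsilon$.
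\end{lemma}

\begin{proof}
We will have $N\geq20$. Then for large $k$ and $0\leq\sigma\leq k^{-2}$ the
function $\Theta_{\sigma}$ differs from $e^{-k^{2}\sigma}e_{k}$ by at most $1$
in $C^{2}$, and so
\begin{equation}\label{nondeg}
(\partial_{y}\Theta_{\sigma})^{2}+(\partial^{2}_{y}\Theta_{\sigma})^{2}\geq1 .
\end{equation}

We claim that there is $\gamma=\gamma(d)\in(0,1/5]$ such that the following
holds for all $\delta\leq\delta(d)$. {\em If $h:=\delta^{\gamma}\leq k^{-3}$,
$0\leq\sigma_{0}\leq k^{-2}-2h$, and $\|u_{0}-\Theta_{\sigma_{0}}\|\leq\delta$,
then there are a control $b$ of duration $h$ and
$\sigma_{1}\in[\sigma_{0}+h,\sigma_{0}+2h]$ such that}
\begin{equation}\label{step}
|b|\leq\delta^{1/20},\qquad\|S_{b}u_{0}-\Theta_{\sigma_{1}}\|\leq\delta^{21/20}.
\end{equation}

The claim implies the lemma. Indeed, take $N=4/\gamma$, $\delta_{0}=2k^{-N}$,
$\delta_{n+1}=\delta_{n}^{21/20}$. For large $k$ we have
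$\delta_{0}^{\gamma}\leq k^{-3}$, $\delta_{0}^{1/20}\leq1/k$, and
$2\sum_{n}\delta_{n}^{\gamma}\leq k^{-2}$. Apply the claim repeatedly, starting
with $\sigma_{0}=0$, until $\delta_{n}\leq\varepsilon$. Then use the zero
control until the index of $\Theta$ reaches $k^{-2}$.

In the proof of the claim, $f=O(\delta^{\alpha})$ means that each derivative
of $f$ in $(t,x,y)$, the zeroth included, is bounded by
$Ch^{-C}\delta^{\alpha}$, where $C$ depends only on $d$ and the order of the
derivative. Only finitely many orders are needed, and $\gamma$ is chosen last.

Set $P=\partial_{t}-\Delta$. Take cutoff functions $\chi,\zeta=O(1)$ of
$t\in[0,h]$ with values in $[0,1]$ such that $\chi=1$ on $[0,h/3]$, $\chi=0$ on
$[2h/3,h]$, $\zeta\in C^{\infty}_{0}(0,h)$, and $\zeta=1$ on $[h/3,2h/3]$.
Introduce
$$
\sigma(t)=\sigma_{0}+t+\delta^{4/5}\int_{0}^{t}\zeta^{2}\,ds,\qquad
\bar\Theta_{t}=\Theta_{\sigma(t)},\qquad W=\partial_{y}\bar\Theta,
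$$
$$
v_{t}=e^{t\Delta}(u_{0}-\Theta_{\sigma_{0}}),\qquad g=P(\chi v)=\chi'v .
$$
Then $W=O(1)$, $\|v_{t}\|\leq\delta$, $g=O(\delta)$, and
$P\bar\Theta=\delta^{4/5}\zeta^{2}\partial_{y}W$.

For a smooth $f$ put
$$
r=-\frac{f}{2(W^{2}+(\partial_{y}W)^{2})},\qquad Rf=W^{2}r,
$$
$$
Qf=WPr+2rPW-4\partial_{y}W\partial_{y}r+2Wr .
$$
The product rule gives
\begin{equation}\label{algebraic}
PRf=f+WQf .
\end{equation}
By \eqref{nondeg}, $R$ and $Q$ are differential operators with coefficients
that are $O(1)$ and independent of $x$.

Write $g=g^{\circ}+\partial_{y}G$, where $g^{\circ}$ has zero mean in $x$ and
$G=G(t,y)$ has zero mean in $y$. This is possible since $g_{t}\in\cH$. Let
$$
w^{1}=-Rg^{\circ},\qquad w^{2}=-\partial_{y}RG,\qquad
b'=(-\nabla_{x}\Delta_{x}^{-1}\partial_{y}Qg^{\circ},\,Qg^{\circ}).
$$
These functions are $O(\delta)$ and vanish for $t\notin[h/3,2h/3]$, and
$\dv b'=0$. If $\gamma$ and $\delta$ are small, then $|QG|\leq\delta^{4/5}/2$
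and
$$
a:=\delta^{2/5}\zeta\,(1-\delta^{-4/5}QG)^{1/2}=O(\delta^{2/5}).
$$
Since $a^{2}=\delta^{4/5}\zeta^{2}-QG$, it follows from \eqref{algebraic} that
\begin{equation}\label{first}
P(\bar\Theta+\chi v+w^{1}+w^{2})+b'\cdot\nabla\bar\Theta=\partial_{y}(a^{2}W).
\end{equation}

We cancel the right-hand side by an oscillating flow. Take an integer
$M\in[\delta^{-1/3},2\delta^{-1/3}]$. Let $b''$ have the $x^{1}$-component
$-\sqrt2\,\partial_{y}a\sin Mx^{1}$, the $y$-component $\sqrt2\,Ma\cos Mx^{1}$,
and no others. Then $\dv b''=0$. For $w^{3}=-\sqrt2\,M^{-1}aW\cos Mx^{1}$ we
compute
\begin{equation}\label{second}
\begin{split}
Pw^{3}+b''\cdot\nabla\bar\Theta
&=-\sqrt2\,M^{-1}\cos(Mx^{1})\,(\partial_{t}-\partial_{y}^{2})(aW),\\
b''\cdot\nabla w^{3}&=-\partial_{y}(a^{2}W)-a^{2}\partial_{y}W\cos2Mx^{1}.
\end{split}
\end{equation}
The two terms with cosines on the right are $x^{1}$-derivatives of functions
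bounded by $Ch^{-C}\delta^{16/15}$. Now let $b=b'+b''$ and
$\tilde u=\bar\Theta+\chi v+w^{1}+w^{2}+w^{3}$. We have
$|b|\leq Ch^{-C}\delta^{1/15}$. The terms of
$P\tilde u+b\cdot\nabla\tilde u$ not listed in \eqref{first} and
\eqref{second} add up to
$\dv\big(b(\chi v+w^{1}+w^{2})+b'w^{3}\big)$. Therefore
$$
P\tilde u+b\cdot\nabla\tilde u=\dv F,\qquad\|F_{t}\|\leq Ch^{-C}\delta^{16/15}.
$$
Also $\tilde u_{0}=u_{0}$ and $\tilde u_{h}=\Theta_{\sigma(h)}$, so the energy
estimate gives
$$
\|S_{b}u_{0}-\Theta_{\sigma(h)}\|^{2}\leq\int_{0}^{h}\|F_{t}\|^{2}\,dt .
$$
Choosing $\gamma$ so small that $Ch^{-C}\leq\delta^{-1/60}$ for small
$\delta$, we arrive at \eqref{step}.
\end{proof}

The remaining results of this section concern bounded complex-valued solutions
of
\begin{equation}\label{schr}
\partial_{t}z=\partial_{y}^{2}z+iVz,\qquad y\in\bR,
\end{equation}
with a real bounded potential $V(t,y)$. By the Feynman--Kac formula
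$|z_{t}|\leq e^{t\partial_{y}^{2}}|z_{0}|$. Hence the evolution contracts the
norms in $L_{1}$ and $L_{\infty}$.

\begin{lemma}\label{lemma wave}
There are absolute constants $\varepsilon_{1},C>0$ such that the following
holds. If $q\in[1,2]$, $r$ is $\pi$-periodic, and $\|r\|\leq\varepsilon_{1}$,
then there is a smooth $\pi$-periodic potential on $[0,2]\times\bR$ with
$|V|\leq C\|r\|$ that takes $z_{0}=e^{iqy}(1+r)$ to a multiple of $e^{iqy}$ at
time $2$.
\end{lemma}

\begin{proof}
For real $\Psi,\Phi$ the function $z=\exp(iqy-q^{2}t+\Psi+i\Phi)$ satisfies
\eqref{schr} if and only if
\begin{gather}
(q+\partial_{y}\Phi)^{2}=q^{2}+\partial_{y}^{2}\Psi+(\partial_{y}\Psi)^{2}-\partial_{t}\Psi,
\label{real}\\
V=\partial_{t}\Phi-\partial_{y}^{2}\Phi-2\partial_{y}\Psi\,(q+\partial_{y}\Phi).
\label{imag}
\end{gather}
If $\varepsilon_{1}$ is small, then for $t\in[1,2]$ the solution with $V=0$ has
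this form with $\pi$-periodic $\Psi^{0},\Phi^{0}$ whose derivatives of order
at most four are bounded by $C\|r\|$.

Take a smooth $\chi(t)$ equal to $1$ near $t=1$ and to $0$ near $t=2$. Let $J$
be the right-hand side of \eqref{real} with $\chi\Psi^{0}$ in place of $\Psi$.
By the implicit function theorem there is a unique small $\mu(t)$ such that
the mean of $(J-\mu)^{1/2}$ in $y$ is $q$. It is smooth, and
$|\mu|+|\mu'|\leq C\|r\|$. Set $\Psi=\chi\Psi^{0}+\int_{1}^{t}\mu\,ds$. Let
$\Phi$ be the $\pi$-periodic function that has the same mean as
$\chi\Phi^{0}$ and satisfies $\partial_{y}\Phi=(J-\mu)^{1/2}-q$. Then
\eqref{real} holds, and \eqref{imag} defines $V$ with $|V|\leq C\|r\|$.

Near $t=1$ we have $\mu=0$, $\Psi=\Psi^{0}$, $\Phi=\Phi^{0}$, and $V=0$, so we
can set $V=0$ for $t\leq1$. Near $t=2$ we have $\Phi=0$, and $\Psi$ is
constant.
\end{proof}

\begin{lemma}\label{lemma damping}
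There is an absolute constant $C$ such that for any integer $n\geq1$ and any
$\tau>0$ there is a smooth potential on $[0,\tau]\times\bR$, vanishing for $t$
near $0$ and $\tau$, such that $|V|\leq Cn/\tau$ and the solution of
\eqref{schr} with $z_{0}=1$ satisfies $|z_{\tau}|\leq e^{-n^{2}}$.
\end{lemma}

\begin{proof}
First we allow $V$ to have finitely many jumps in $t$. Let $q,q'$ be large and
$q'^{2}-q^{2}=1$. We show that a potential with $|V|\leq C$ takes $e^{-iqy}$
to a multiple of $e^{iq'y}$ in time at most $C$. Set $\kappa=(q+q')/2$ and
$\varepsilon=1/(4\kappa^{2})$, so that $q=\kappa(1-\varepsilon)$ and
$q'=\kappa(1+\varepsilon)$. In the variables $(\kappa^{2}t,\kappa y)$ the task
is to take $e^{i(-1+\varepsilon)y}$ to a multiple of $e^{i(1+\varepsilon)y}$
with $|V|\leq C\varepsilon$ in time at most $C/\varepsilon$.

Let $V=2\sqrt5\,\varepsilon\cos2y$ and
$z=e^{-(1+\varepsilon^{2})t}\sum_{j\text{ odd}}Z_{j}(t)e^{i(j+\varepsilon)y}$.
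Then
$$
Z_{j}'=-(j^{2}-1+2j\varepsilon)Z_{j}+i\sqrt5\,\varepsilon(Z_{j-2}+Z_{j+2}).
$$
The coupling is skew-Hermitian, so $\sum|Z_{j}|^{2}\leq e^{4\varepsilon t}\leq C$
for $t\leq\pi/\varepsilon$. For $|j|\geq3$ we have $j^{2}-1+2j\varepsilon\geq7$,
whence $\sum_{|j|\geq3}|Z_{j}|^{2}\leq C\varepsilon^{2}$. Thus $(Z_{-1},Z_{1})$
satisfies a system of two equations with coefficients of order $\varepsilon$
and a free term of order $\varepsilon^{2}$. For $t\leq\pi/\varepsilon$ it
differs by at most $C\varepsilon$ from the solution of the homogeneous system,
which is
$$
(\cos\varepsilon t+2\sin\varepsilon t,\ i\sqrt5\sin\varepsilon t).
$$
At $\varepsilon t=\pi-\arctan(1/2)$ this vector equals $(0,i)$. At that moment
$z$ is a multiple of $e^{i(1+\varepsilon)y}(1+r)$ with $\pi$-periodic $r$ and
$\|r\|\leq C\varepsilon$. Lemma \ref{lemma wave} completes the task. By
reflection we can also take $e^{iqy}$ to a multiple of $e^{-iq'y}$.

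Next, take a real smooth $\pi$-periodic $\phi$ with
$\|e^{i\phi}-e^{2iy}\|<\varepsilon_{1}/2$. The potential $\phi/\tau_{0}$,
applied for a sufficiently short time $\tau_{0}$, takes $1$ into the
$\varepsilon_{1}$-neighborhood of $e^{2iy}$. By Lemma \ref{lemma wave} and
scaling, $1$ can be taken to a multiple of $e^{iq_{0}y}$, where $q_{0}$ is a
large absolute constant.

Now pass successively through the waves $\exp((-1)^{j}iq_{j}y)$, where
$q_{j}^{2}=q_{0}^{2}+j$, $j=1,\dots,2n$. After each passage keep $V=0$ for a
unit of time. The amplitude never increases, and the $j$th pause multiplies it
by at most $e^{-j}$. So we reach $|z|\leq e^{-2n^{2}}$ in time at most $Cn$
with $|V|\leq C$. Parabolic scaling makes the duration equal to $\tau$ and
gives $|V|\leq Cn/\tau$.

Finally, multiply $V$ by a smooth function of $t$ that vanishes near the jumps
and the end points. By Duhamel's formula this changes $z_{\tau}$ arbitrarily
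little in $L_{\infty}$.
\end{proof}

For an integer $\ell\geq1$ and $s>0$ introduce
$\Gamma_{s}(y)=(4\pi s)^{-1/2}e^{-y^{2}/(4s)}$ and the periodic heat kernel
$$
\varphi_{s}(y)=\sum_{j\in\ell\bZ}e^{-j^{2}s+ijy}
=\frac{2\pi}{\ell}\sum_{j\in\bZ}\Gamma_{s}(y-2\pi j/\ell).
$$

\begin{corollary}\label{corollary strips}
Let $0<\tau\leq s$, $0<w<\pi/\ell$, and let $n\geq1$ be an integer. There is a
smooth $2\pi/\ell$-periodic potential with $|V|\leq Cn/\tau$, vanishing for
$t$ near $0$ and $\tau$ and outside the $w$-neighborhood of $(2\pi/\ell)\bZ$,
such that the solution of \eqref{schr} with $z_{0}=\varphi_{s}$ satisfies
$$
\|z_{\tau}\|_{1}\leq e^{-n^{2}}+Cne^{-w^{2}/(32s)} .
$$
The constant $C$ is absolute.
\end{corollary}

\begin{proof}
Take $V^{0},z^{0}$ from Lemma \ref{lemma damping} with
$s\tau/(s+\tau)\geq\tau/2$ in place of $\tau$, and set $\rho=s/(s+t)$. Direct
differentiation (this is Appell's transformation) shows that
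$$
\tilde z=\Gamma_{s+t}(y)z^{0}(\rho t,\rho y),\qquad
\tilde V=\rho^{2}V^{0}(\rho t,\rho y)
$$
satisfy \eqref{schr} on $[0,\tau]$. Here $|\tilde z_{t}|\leq\Gamma_{s+t}$ and
$|\tilde z_{\tau}|\leq e^{-n^{2}}\Gamma_{s+\tau}$.

Multiply $\tilde V$ by a cutoff function of $y$ that equals $1$ on
$[-w/2,w/2]$ and is supported in $(-w,w)$, and extend the product
periodically. Call the result $V$. Let $z^{\sharp}$ solve \eqref{schr} with
this $V$ and $z^{\sharp}_{0}=\Gamma_{s}$. By Duhamel's formula
$$
\int_{\bR}|z^{\sharp}_{\tau}|\,dy\leq e^{-n^{2}}
+\frac{Cn}{\tau}\int_{0}^{\tau}\!\int_{|y|\geq w/2}\Gamma_{s+t}\,dy\,dt
\leq e^{-n^{2}}+Cne^{-w^{2}/(32s)}.
$$
Since $z=(2\pi/\ell)\sum_{j}z^{\sharp}(t,y-2\pi j/\ell)$, the left-hand side
dominates $\|z_{\tau}\|_{1}$.
\end{proof}

\section{Proof of Theorem \ref{theorem main}}\label{section main}

We begin with the passage from $e_{k}$ to $e_{k+\ell}$, which goes as follows.
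A weak pulse creates a tiny wave in the direction of $x^{1}$, concentrated in
thin strips. Its frequency is $k-\ell$, so it decays more slowly than $e_{k}$
and soon becomes dominant. A second weak pulse, acting on this wave, cancels
$e_{k}$ and creates $e_{k+\ell}$. Then a shear flow supported in the strips
destroys the wave, without affecting functions of $y$. The second pulse also
excites lower modes, and these are compensated in advance by a small change of
the initial state.

Let $N$ be the number from Lemma \ref{lemma track}.

\begin{lemma}\label{lemma cycle}
There exist $C$ and $k_{1}$, depending only on $d$, with the following
property. Let $k\geq k_{1}$, $L=\log k$, and let $\ell\leq L^{2}$ be a divisor
of $k$. Then there are a set $\Sigma\subset\bT^{d}$ and a control $b$ of
duration $T$ satisfying
\begin{equation}\label{cost}
T\leq\frac{CL}{k\ell},\qquad
|b|\leq\frac1k+\frac{C\ell}{\sqrt L}\,I_{\Sigma},\qquad|\Sigma|\leq k^{-1/4},
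\end{equation}
and there is a trigonometric polynomial $\xi(y)\in\cH$ of degree less than $k$
with $\|\xi\|\leq k^{-N}$, such that
$$
S_{b}(e_{k}+\xi)=c(e_{k+\ell}+r),\qquad c\neq0,\quad\|r\|\leq k^{-N-1}.
$$
\end{lemma}

\begin{proof}
Only the variables $x^{1}$ and $y$ are involved, and we write $x$ for $x^{1}$.
Let $m=k-\ell$, $k'=k+\ell$, $t_{*}=L/(k\ell)$, and $\varepsilon=k^{-a}$, where
the large number $a$ is chosen at the end. Define $s$ by
$$
e^{(k^{2}-m^{2})s}=\varepsilon^{-3},\quad\text{so that}\quad
(3a/2)t_{*}\leq s\leq3at_{*}.
$$
We always assume that $k$ is large in terms of $a$. In particular,
$k^{-2}\leq s\leq k^{-3/4}$ and $e^{-k^{2}s}\leq\varepsilon$. In this proof
$f=O(\alpha)$ means that $\|f\|\leq k^{C}\alpha$ with an absolute constant $C$,
{\em independent of\/} $a$. Note that the derivatives of order at most four of
$\varphi_{t}$, $t\geq s$, are bounded by $k^{C}$.

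Let $Y$ be the space of functions of $(x,y)$ in $\cH$ that have period
$2\pi/m$ in $x$ and $2\pi/\ell$ in $y$. All our controls have these periods
and so preserve $Y$. Let $Y_{-}\subset Y$ consist of the functions of $y$
alone with frequencies at most $m$, and let $\Pi$ be the orthogonal projection
on $Y_{-}$. Each Fourier mode in $Y\ominus Y_{-}$ either is independent of $x$
and has frequency at least $k$, or has $x$-frequency at least $m$. Hence, for
$\cE=e^{s(\Delta+k^{2})}$,
\begin{equation}\label{dichotomy}
\begin{split}
\|\cE^{-1}f\|&\leq\varepsilon^{3}\|f\|,\qquad\quad\ f\in Y_{-},\\
\|\cE f\|_{W^{3}_{2}}&\leq k^{C}\varepsilon^{-3}\|f\|,\quad f\in Y\ominus Y_{-}.
\end{split}
\end{equation}

{\em Step 1. Two pulses.} Put
$$
\psi_{2}=-\frac{2}{km}\cos ky\,\sin mx,\qquad\psi_{1}=\varphi_{s}\psi_{2},\qquad
\beta_{j}=(-\partial_{y}\psi_{j},\partial_{x}\psi_{j}).
$$
One checks that
\begin{equation}\label{action}
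\begin{split}
-\beta_{1}\cdot\nabla e_{k}&=\varphi_{s}(1+\cos2ky)\cos mx,\\
-\beta_{2}\cdot\nabla(\varphi_{2s}\cos mx)&=F(y)+\tilde F(y)\cos2mx,
\end{split}
\end{equation}
where $F,\tilde F=O(1)$ and
\begin{equation}\label{F}
F=\frac1k\,\partial_{y}(\varphi_{2s}\cos ky)
=-\sum_{0<j\in\ell\bZ}\frac jk\big(e^{-2(j-k)^{2}s}+e^{-2(j+k)^{2}s}\big)e_{j}.
\end{equation}

Fix a nonnegative $\omega\in C^{\infty}_{0}(0,1)$ with unit integral. Let
$\alpha_{1}=\varepsilon^{2}$, $\alpha_{2}=\varepsilon$, and
$\tau_{j}=k^{C_{0}}\alpha_{j}$. The $j$th pulse is the control
$(\alpha_{j}/\tau_{j})\omega(t/\tau_{j})\beta_{j}$ of duration $\tau_{j}$. We
choose the absolute constant $C_{0}$ so that both pulses are bounded by $1/k$.
For large $a$ we have $\tau_{j}\leq t_{*}$. The corresponding operators $S_{j}$
satisfy
\begin{equation}\label{pulse}
S_{j}f=e^{\tau_{j}\Delta}f-\alpha_{j}\beta_{j}\cdot\nabla f
+O\big(\alpha_{j}^{2}\|f\|_{W^{3}_{2}}\big).
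\end{equation}
To see this, drop the index $j$ and set $v_{t}=e^{t\Delta}f$,
$\Omega(t)=\int_{0}^{t/\tau}\omega$. The function
$v-\alpha\Omega\beta\cdot\nabla v$ satisfies \eqref{eq} up to the error
$$
-\alpha\Omega(\partial_{t}-\Delta)(\beta\cdot\nabla v)
-\alpha^{2}\Omega\Omega'(\beta\cdot\nabla)^{2}v .
$$
The integral over $[0,\tau]$ of the $L_{2}$-norm of this error is at most
$k^{C}\alpha^{2}\|f\|_{W^{2}_{2}}$. It remains to observe that
$\beta\cdot\nabla(v_{\tau}-f)=O(\alpha\|f\|_{W^{3}_{2}})$.

{\em Step 2. Choice of $\xi$.} We use the following simple fact. If an affine
map satisfies $\|R(\xi)\|\leq A+B\|\xi\|$ for all $\xi$, then its linear part
has norm at most $B$.

By \eqref{action} and \eqref{pulse}, for $\xi\in Y_{-}$,
$$
S_{1}(e_{k}+\xi)=e^{-k^{2}\tau_{1}}e_{k}+\xi
+\varepsilon^{2}\varphi_{s}(1+\cos2ky)\cos mx+R_{1}(\xi),
$$
where $R_{1}$ is affine and $R_{1}(\xi)=O(\varepsilon^{4}+\varepsilon^{2}\|\xi\|)$.
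Hence, if $a$ is large, for each $\eta\in Y_{-}$ the equation
$\xi+\Pi R_{1}(\xi)=\cE^{-1}\eta$ has a unique solution $\xi\in Y_{-}$. It is
affine in $\eta$, and by \eqref{dichotomy}
$$
\xi=O(\varepsilon^{3}(1+\|\eta\|)),\qquad
R_{1}(\xi)=O(\varepsilon^{4}(1+\|\eta\|)).
$$
With this $\xi$ we get
$$
f:=\cE S_{1}(e_{k}+\xi)=e_{k}+\eta+\varepsilon^{-1}\varphi_{2s}\cos mx+R_{2}(\eta),
$$
where $\|R_{2}(\eta)\|_{W^{3}_{2}}\leq k^{C}\varepsilon(1+\|\eta\|)$. Indeed,
$R_{2}$ is the sum of $(e^{-k^{2}\tau_{1}}-1)e_{k}$, of $\cE(1-\Pi)R_{1}(\xi)$,
which is estimated by \eqref{dichotomy}, and of
$\varepsilon^{2}\cE(\varphi_{s}\cos2ky\cos mx)$. The norm of the last function
in $W^{3}_{2}$ is at most $k^{C}\varepsilon^{-1}e^{-2k^{2}s}$, because
$j^{2}+(j\mp2k)^{2}=2k^{2}+2(j\mp k)^{2}$.

Apply \eqref{pulse} and \eqref{action} once more. With $s'=2s+\tau_{2}$ and
$\Xi=\varepsilon^{-1}e^{-m^{2}\tau_{2}}\varphi_{s'}\cos mx$ we obtain
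$$
S_{2}f=e_{k}+\eta+F+\tilde F\cos2mx+\Xi+R_{3}(\eta),
$$
where $R_{3}$ is affine and $R_{3}(\eta)=O(\varepsilon(1+\|\eta\|))$. Choose
$\eta\in Y_{-}$ so that
$$
\eta+\Pi F+\Pi R_{3}(\eta)=0 .
$$
Then $\eta=O(1)$, $\xi=O(\varepsilon^{3})$, and $\Pi S_{2}f=0$. In \eqref{F} the
coefficient of $e_{k}$ is $-1-e^{-8k^{2}s}$. The coefficient of $e_{k'}$ is
$-c_{0}$ with $c_{0}\geq e^{-2\ell^{2}s}\geq1/2$. Therefore
\begin{equation}\label{after}
S_{2}f=-c_{0}e_{k'}+F_{+}+\tilde F\cos2mx+\Xi+R_{4},
\end{equation}
where $F_{+}=O(1)$ is a function of $y$ with frequencies at least $k+2\ell$,
and $R_{4}\in Y\ominus Y_{-}$, $R_{4}=O(\varepsilon)$.

{\em Step 3. The shear.} Let $\tau_{3}=\nu t_{*}$, where $1\leq\nu\leq a$, so
that $\tau_{3}\leq s'$. Take $V$ and $z$ from Corollary \ref{corollary strips}
with $\tau_{3},s'$ in place of $\tau,s$, and with
$$
w=k^{-1/3},\qquad n=\lceil(6aL)^{1/2}\rceil .
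$$
Since $w^{2}/s'\geq k^{1/12}/3$, we have $\|z_{\tau_{3}}\|_{1}\leq\varepsilon^{5}$.
Also $|z|\leq k^{C}$, and hence $z_{\tau_{3}}=O(\varepsilon^{2})$.

The third control is $(-V(t,y)/m,0)$, of duration $\tau_{3}$. It is bounded by
$Cn/(m\tau_{3})\leq C(a)\ell/\sqrt L$, and it vanishes outside a set $\Sigma$
of measure $w\ell/\pi\leq k^{-1/4}$. Let $S_{3}$ be its operator and
$\cD=e^{k'^{2}\tau_{3}}S_{3}$. On functions of $y$ the operator $S_{3}$ is
$e^{\tau_{3}\Delta}$. It preserves the space of functions with a given
$x$-frequency $j$, and by the energy estimate its norm there is at most
$e^{-j^{2}\tau_{3}}$. Moreover,
$$
S_{3}(\varphi_{s'}\cos mx)=e^{-m^{2}\tau_{3}}\operatorname{Re}(e^{imx}z_{\tau_{3}}).
$$
Now $k'^{2}-m^{2}=4k\ell$ and $e^{k\ell\tau_{3}}=k^{\nu}$, while both
$(k+2\ell)^{2}$ and $4m^{2}$ exceed $k'^{2}+2k\ell$. It follows that
$$
\cD e_{k'}=e_{k'},\quad\cD(F_{+}+\tilde F\cos2mx)=O(k^{-2\nu}),\quad
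\cD(\Xi+R_{4})=O(k^{4\nu}\varepsilon).
$$
By \eqref{after} we conclude that
$$
\|\cD S_{2}\cE S_{1}(e_{k}+\xi)+c_{0}e_{k'}\|\leq k^{C}(k^{-2\nu}+k^{4\nu-a}),
\qquad\|\xi\|\leq k^{C-3a},
$$
with $C$ independent of $\nu$ and $a$. Fix $\nu$ so that $2\nu\geq C+N+2$. Then
fix $a\geq6\nu$ large enough for Steps 1 and 2.

Let $b$ consist of the first pulse, a pause of length $s$, the second pulse,
and the shear. Then $S_{b}$ is a positive multiple of $\cD S_{2}\cE S_{1}$, and
$b$ has all the required properties.
\end{proof}

Introduce the open cones
$$
\cU_{k}=\{c(e_{k}+r):\ c\neq0,\ r\in\cH,\ \|r\|<k^{-N}\}.
$$

\begin{corollary}\label{corollary cycle}
Let $k$ be large, $\ell$ be as in Lemma \ref{lemma cycle}, and $u\in\cU_{k}$.
Then there is a control $b$ satisfying \eqref{cost}, with $C=C(d)$, such that
$S_{b}u\in\cU_{k+\ell}$ and $\|S_{b}u\|\leq\|u\|/2$.
\end{corollary}

\begin{proof}
We may assume that $\|u-e_{k}\|<k^{-N}$. Take $\xi$ from Lemma
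\ref{lemma cycle} and set $\Theta_{0}=e^{-1}e^{-k^{-2}\Delta}(e_{k}+\xi)$. Then
$\|\Theta_{0}-e_{k}\|\leq\|\xi\|\leq k^{-N}$. Lemma \ref{lemma track} brings $u$
as close as we wish to $e^{-1}(e_{k}+\xi)$, whose norm is less than $\|u\|/2$.
The control from Lemma \ref{lemma cycle} maps this function into the open set
$\cU_{k+\ell}$, and so it does the same to all nearby functions.
\end{proof}

For assertion (ii) we need one more lemma. Denote by $\cR(u)$ the closure in
$\cH$ of the set of all $cS_{b}u$, where $c\in\bR$ and $b$ is a control.

\begin{lemma}\label{lemma reach}
If $0\neq u\in\cH$, then $e_{k}\in\cR(u)$ for every $k\geq1$.
\end{lemma}

\begin{proof}
The set $\cR=\cR(u)$ is closed and invariant under multiplication by scalars
and under all $S_{b}$, in particular under $e^{t\Delta}$. Let $\beta$ be a
smooth divergence-free field with flow $\Phi_{t}$, and let $v\in\cR$. Using
the controls $-\tau^{-1}\omega(t/\tau)\beta$ with $\tau\downarrow0$, we see that
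$v\circ\Phi_{1}\in\cR$. Hence $v\circ\Phi_{t}\in\cR$ for all $t$.

Write $x^{d}=y$ and let $A_{i}$ be the averaging in $x^{i}$. If $\Phi_{t}$ is
the shear $x^{i}\mapsto x^{i}+t\sin x^{j}$, $j\neq i$, then
$v\circ\Phi_{t}\to A_{i}v$ weakly as $t\to\infty$, by the Riemann--Lebesgue
lemma. Since $e^{s\Delta}$ is compact, $e^{s\Delta}A_{i}v\in\cR$ for $s>0$, and
so $A_{i}v\in\cR$. Consequently, if $A$ is a product of some of the $A_{i}$,
and $v\in\cR$ is smooth with $Av=0$, then
\begin{equation}\label{derivative}
A(\beta\cdot\nabla v)=\lim_{t\to0}t^{-1}A(v\circ\Phi_{t})\in\cR .
\end{equation}

Start with $v=e^{\Delta}u\ne0$. If $v$ depends only on $y$, replace it with
$v(y+\sin x^{1})$. Now $\partial v/\partial x^{j}\not\equiv0$ for some $j<d$. If
$A_{d}v\neq0$, put $w=A_{d}v$. Otherwise put
$w=A_{d}(\rho(y)\,\partial v/\partial x^{j})$, with a smooth $\rho$ chosen so
that $w\neq0$, and use \eqref{derivative}. In both cases $w\in\cR$ is a smooth
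nonzero function of $x$ alone. Finally, apply \eqref{derivative} to $w$ with
$A=A_{1}\cdots A_{d-1}$ and
$$
\beta=(k\sin ky\,\nabla_{x}\Delta_{x}^{-1}w,\ w\cos ky).
$$
We get $-k\|w\|^{2}e_{k}\in\cR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem main}]
Set $K_{i}=\sup_{p\geq2}2^{-i/(4p)}/\theta(p)$. If $k\geq2^{i}$ and
$|\Sigma|\leq k^{-1/4}$, then $\|I_{\Sigma}\|_{\theta}\leq K_{i}$. Since $\theta$
is nondecreasing,
$$
\frac{2^{-i/(2p)}}{\theta^{2}(p)}\leq\frac{1}{\log2}\int_{p/2}^{p}
\frac{2^{-i/(4\sigma)}}{\theta^{2}(\sigma)}\,\frac{d\sigma}{\sigma}.
$$
Extend the integration to $[1,\infty)$ and use that
$\sum_{i\geq1}2^{-i/(4\sigma)}\leq C\sigma$. Then \eqref{osgood} yields
$\sum K_{i}^{2}<\infty$. Choose $\lambda_{i}\to\infty$ with
$\sum\lambda_{i}^{2}K_{i}^{2}<\infty$, and let
$B_{i}=\min(i,1/(\lambda_{i}K_{i}))$. We have
\begin{equation}\label{B}
\sum_{i}B_{i}^{-2}<\infty,\qquad B_{i}K_{i}\to0 .
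\end{equation}
Let $\ell_{i}$ be the power of $2$ in the interval
$(B_{i}\sqrt i/2,B_{i}\sqrt i]$. For large $i$ it is an integer dividing
$2^{i}$, and $\ell_{i}\leq(i\log2)^{2}$.

Take a large $i_{0}$ and any initial state in $\cU_{2^{i_{0}}}$. For
$i=i_{0},i_{0}+1,\dots$ apply Corollary \ref{corollary cycle} successively with
$\ell=\ell_{i}$ and
$$
k=2^{i},\ 2^{i}+\ell_{i},\ \dots,\ 2^{i+1}-\ell_{i}.
$$
By \eqref{cost}, the controls with a given $i$ have total duration at most
$$
\frac{2^{i}}{\ell_{i}}\cdot\frac{Ci}{2^{i}\ell_{i}}\leq CB_{i}^{-2},
$$
and they satisfy $\|b_{t}\|_{\theta}\leq2^{-i}+CB_{i}K_{i}$. By \eqref{B} all
these controls together form a drift on a finite interval $[0,T)$, and
$\|b_{t}\|_{\theta}\to0$ as $t\uparrow T$. Each control at least halves the
norm of the solution, so \eqref{ext} holds. Both $T$ and
$\sup_{t}\|b_{t}\|_{\theta}$ are at most $\varepsilon$ if $i_{0}$ is large
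enough. This proves (i).

To prove (ii), fix $i_{0}$ corresponding to $\varepsilon=1$ and put
$\cU=\cU_{2^{i_{0}}}$. It suffices to bring any $u_{0}\neq0$ into $\cU$ by a
control bounded by a constant independent of $u_{0}$. Let $\Pi_{1}$ be the
projection on the first eigenspace of $-\Delta$ in $\cH$. By Lemma
\ref{lemma reach}, each point of the unit sphere of this eigenspace is mapped
into $\cU$ by some control, and the same control serves a neighborhood of the
point in $\cH$. By compactness, finitely many controls serve a neighborhood of
the whole sphere. Let $E\geq1$ be a bound for all of them.

Again by Lemma \ref{lemma reach}, $\Pi_{1}S_{b}u_{0}\neq0$ for some control
$b$. The function $\lambda\mapsto\Pi_{1}S_{\lambda b}u_{0}$ is real analytic on
$\bR$, as is seen from the Duhamel series. Therefore it is different from zero
at some $\lambda$ with $|\lambda b|\leq1$. Apply the control $\lambda b$ and
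then wait. Under the heat flow $u_{t}/\|u_{t}\|$ converges to a point of the
sphere. So, after a finite time, one of our finitely many controls maps
$u_{t}$ into $\cU$.
\end{proof}

\section{Proof of Theorem \ref{theorem converse}}\label{section converse}

Let $[0,T_{1})\subset[0,T)$ be the largest interval on which $u_{t}\neq0$. It
suffices to show that $\|u_{t}\|$ is bounded away from zero on it. For
$0<t<T_{1}$ the solution is smooth. Introduce
$$
\Lambda=\frac{\|\nabla u\|^{2}}{\|u\|^{2}}\geq1,\qquad
Z=\frac{\|\Delta u+\Lambda u\|}{\|u\|},
$$
so that $\|\Delta u\|^{2}=(\Lambda^{2}+Z^{2})\|u\|^{2}$. Since
$\Delta u+\Lambda u$ is orthogonal to $u$,
\begin{equation}\label{quotient}
\Lambda'=-2Z^{2}+\frac{2(b\cdot\nabla u,\Delta u+\Lambda u)}{\|u\|^{2}}
\leq-Z^{2}+\frac{\|b\cdot\nabla u\|^{2}}{\|u\|^{2}} .
\end{equation}

For $p\geq2d$ we have
$$
\|\nabla u\|_{2p/(p-2)}\leq C(d)\|\nabla u\|^{1-d/p}\|\Delta u\|^{d/p}.
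$$
For $p=2d$ this is a Sobolev inequality, and for larger $p$ it follows from
that case by H\"older's inequality. Take $p=p_{t}=2d(1+\log\Lambda_{t})$, so
that $\Lambda^{d/p}\leq e^{1/2}$. With constants depending only on $d$ and
$\sup_{t}\|b_{t}\|_{\theta}$, we obtain
$$
\frac{\|b\cdot\nabla u\|^{2}}{\|u\|^{2}}
\leq C\theta^{2}(p)\Lambda^{1+d/p}\Big(1+\frac{Z^{2}}{\Lambda^{2}}\Big)^{d/p}
\leq C\theta^{2}(p)(\Lambda+Z).
$$
The term with $Z$ is absorbed by $-Z^{2}$ in \eqref{quotient}. This gives
$\Lambda'\leq C(\theta^{2}(p)\Lambda+\theta^{4}(p))$, that is,
$$
\frac{dp_{t}}{dt}\leq C\mu(p_{t}),\qquad
\mu(p):=\theta^{2}(p)+\theta^{4}(p)e^{-p/(2d)} .
$$

The integral of $\theta^{-2}$ over the set where $\theta^{2}(p)>e^{p/(2d)}$ is
finite, and outside this set $\mu\leq2\theta^{2}$. Hence
$\int^{\infty}dp/\mu(p)=\infty$. It follows that $p_{t}$, and with it
$\Lambda_{t}$, is bounded on $[T_{1}/2,T_{1})$. Since
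$(\log\|u_{t}\|)'=-\Lambda_{t}$, the norm $\|u_{t}\|$ stays away from zero,
as required. \qed

\end{document}
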